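\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\na}{\mathbb N}
\newcommand{\z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title{Normality of some classical Lambert series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $b\ge2$ be an integer. We prove that the number $\sum_n f(n)b^{-n}$ is normal in base $b$ for a wide class of integer-valued additive and multiplicative functions $f$. This establishes the normality of several classical constants which were previously known to be irrational. For example:
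\begin{itemize}
\item The number $\sum_p 1/(b^p-1)$, where $p$ runs over the primes, is normal in base $b$. In particular, $\sum_p 1/(2^p-1)$ is normal in base $2$.
\item If $\cP$ is any set of primes, then $\sum_{p\in\cP}1/(b^p-1)$ is normal in base $b$ if and only if $\sum_{p\in\cP}1/p=\infty$.
\item If $b$ is not a power of $2$, then $\sum_n 1/(b^n-1)$ and $\sum_n 1/(b^n+1)$ are normal in base $b$. For $b=8,16,32,\dots$ the first of these numbers is not normal in base $b$.
\end{itemize}
The proof examines many parts of the expansion simultaneously, linking them by multiplicative shifts. Because the multiplication table is sparse, the large prime factors, which sieve methods cannot control, then carry too little information to bias the digits.
\end{abstract}

\maketitle

\section{Introduction}

Almost every real number is normal in every base. This is the theorem with which Borel \cite{Bo09} introduced the following notion.

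\begin{defn}
Let $b\ge2$ be an integer. A real number is \emph{normal in base $b$} if, for each $k$, every word of length $k$ over $\{0,1,\dots,b-1\}$ occurs in its base $b$ expansion with limiting frequency $b^{-k}$.
\end{defn}

Many normal numbers can be written down. The most familiar is Champernowne's $0.123456789101112\ldots$ \cite{Ch33}. The same principle of concatenation underlies the constant of Copeland and Erd\H os \cite{CE46}, the numbers formed by stringing together values of arithmetic functions \cite{Va13,PV15}, and the normal subsets of amenable semigroups constructed by Bergelson, Downarowicz and Misiurewicz \cite{BDM20}. Another family consists of the lacunary series of Stoneham \cite{St73} and of Bailey and Crandall \cite{BC02}, whose expansions are pieced together from those of rational numbers.

All these examples were devised in order to be normal. A basic problem of the subject is to prove the normality of constants which have arisen for other reasons. In this paper we do so for some values of Lambert series.

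For an arithmetic function $f\colon\na\to\z$ of at most polynomial growth, put
\[
\alpha_b(f)=\sum_{n=1}^\infty\frac{f(n)}{b^n}.
\]
Let $\omega(n)$ be the number of prime divisors of $n$ and $\tau(n)$ the number of all its divisors.\footnote{Throughout, the letter $p$ denotes a prime.} Expanding geometric series gives
\begin{equation}\label{two}
\alpha_b(\omega)=\sum_{p}\frac1{b^p-1},\qquad
\alpha_b(\tau)=\sum_{n=1}^\infty\frac1{b^n-1}.
\end{equation}
The coefficients are unbounded, so the values $f(n)$ overlap and the digits are produced by carrying.

Erd\H os \cite{Er48} proved in 1948 that $\alpha_b(\tau)$ is irrational, and Borwein \cite{Bw91} treated more general series, among them $\sum_n1/(b^n+1)$. The number $\alpha_2(\tau)$ is known as the Erd\H os--Borwein constant. Its normality is discussed in \cite{BC02}, and the occurrence of individual words in its expansion in \cite{Cr12,Ca26}.

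The first series in \eqref{two} has been more resistant. Its irrationality for $b=2$ was an old question of Erd\H os (see \cite[p.~61]{EG80}). Pratt \cite{Pr24} answered it under a prime tuples conjecture. Tao and Ter\"av\"ainen \cite{TT25} answered it unconditionally, using Pilatte's quantitative estimates for two-point correlations of multiplicative functions, and they note that their method applies to every base. To the best of our knowledge, neither number in \eqref{two} was known to be normal for any $b$.

Recall that $f$ is \emph{additive} if $f(mn)=f(m)+f(n)$ for coprime $m,n$, and \emph{multiplicative} if $f(1)=1$ and $f(mn)=f(m)f(n)$ for coprime $m,n$. We will assume that, for some constant $C>0$,
\begin{equation}\label{growth}
|f(p^a)|\le(a+1)^C\quad\text{for all primes $p$ and all }a\ge1.
\end{equation}
Our main results are the following two theorems.

\begin{thm}\label{add}
Let $b\ge2$ and let $f\colon\na\to\z$ be an additive function satisfying \eqref{growth}. Then $\alpha_b(f)$ is normal in base $b$ if and only if
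\[
\sum_{p:\,f(p)\ne0}\frac1p=\infty.
\]
\end{thm}

\begin{thm}\label{mult}
Let $b\ge2$ and let $f\colon\na\to\z$ be a multiplicative function satisfying \eqref{growth} and
\[
\sum_{p:\,f(p)\ne1}\frac1p=\infty.
\]
Suppose that $b$ has a prime factor $\ell$ such that, for all but finitely many $p$, we have $f(p)\neq-1$ and $\ell\nmid f(p)$. Then $\alpha_b(f)$ is normal in base $b$.
\end{thm}

Thus $\sum_p1/(2^p-1)$ is normal in base $2$, and
\[
\frac19+\frac1{99}+\frac1{999}+\cdots=0.122324243426244526\ldots
\]
is normal in base $10$. In particular, we obtain a new proof of the irrationality theorem of \cite{TT25}, which uses no correlation estimates for multiplicative functions.

Let us explain the idea for $f=\omega$. The digits following the $n$th place are those of $\sum_{j\ge1}\omega(n+j)b^{-j}$ modulo $1$. Sieve methods describe the small prime factors of $n+1,n+2,\dots$ very well, and these factors alone produce random digits. The difficulty is that the large prime factors might cancel this randomness. By a theorem of Rauzy \cite{Ra76}, a perturbation of zero entropy cannot destroy normality, but the large prime factors do not have zero entropy.

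We make their entropy negligible by means of the multiplicative shifts $(f(n))_n\mapsto(f(dn))_n$, whose interplay with ordinary normality is a theme of \cite{BDM20}. Choose a large $x$ at random and inspect the expansion near all the places $x/d$ at once, where $D<d\le(1+\eps)D$ and $D$ grows very slowly. An integer $m$ near $x/d$ has the same large prime factors as $dm$, which lies near $x$. The integers having a divisor in $(D,2D]$ form a set whose density tends to zero, so the products $dm$ take far fewer values than there are pairs $(d,m)$. Consequently, the large prime factors carry only $o(1)$ bits of information per inspected digit.

On the other hand, if $m$ has no prime factor up to $2D$, then the product $dm$ arises from just one pair. Such $m$ are rare, but $\omega(m)$ fluctuates so widely that each of them randomizes a long string of digits. This gives enough independence between different $d$ for a bias to be exponentially unlikely, and a union bound then disposes of every possible behavior of the large primes.

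The use of dilations to link correlations at different scales goes back to Tao \cite{Ta16} and is also important in \cite{TT25}. As we understand it, composite dilation factors of nearly equal size play a role in the recent work \cite{OA26} on two-point correlations. No result from these papers is needed here. Our arithmetic tools are classical: a crude form of the Kubilius model \cite{Ku64}, a variance estimate for reduced residues \cite{HS73}, and the upper bound in the multiplication table problem \cite{Er60,Fo08}.

The paper is organized as follows.

\smallskip
$\bullet$ Section \ref{pre} collects the standard facts that we need.

\smallskip
$\bullet$ In Section \ref{dig} we prove a large deviation inequality for expansions in which a sparse set of coefficients is chosen at random from arithmetic or geometric progressions.

\smallskip
$\bullet$ Section \ref{win} describes the small, medium and large prime factors of the integers in a short window.

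\smallskip
$\bullet$ In Section \ref{main} we prove Theorems \ref{add} and \ref{mult}.

\smallskip
$\bullet$ Section \ref{ex} contains the applications to Lambert series. We also show there that the hypothesis on $b$ in Theorem \ref{mult} cannot be dropped. The Erd\H os--Borwein constant itself is not covered by our theorems, and we end with a question about it.

\section{Preliminaries}\label{pre}

We write $e(u)=\exp(2\pi iu)$ and $[M]=\{1,\dots,M\}$. Euler's function is denoted by $\varphi$ and the $\ell$-adic valuation by $v_\ell$.

By the criteria of Wall and Weyl (see \cite[Chapters 1 and 4]{Bu12}), a number $\alpha$ is normal in base $b$ if and only if
\begin{equation}\label{weyl}
\lim_{N\to\infty}\frac1N\sum_{0\le n<N}e(hb^n\alpha)=0\quad\text{for every integer }h\ne0.
\end{equation}
For $\alpha=\alpha_b(f)$ we have
\begin{equation}\label{tail}
b^n\alpha\equiv\sum_{j=1}^\infty f(n+j)b^{-j}\pmod 1.
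\end{equation}

We will treat the \emph{additive case} and the \emph{multiplicative case} together. Put $\iota=0$ in the first case and $\iota=1$ in the second, and let
\[
\cP=\{p:f(p)\ne\iota\},\qquad V(u)=\sum_{p\in\cP,\ p\le u}\frac1p.
\]

\begin{lem}\label{mean}
If $f$ is additive or multiplicative and satisfies \eqref{growth}, then there is a constant $C_1$ such that $\sum_{n\le u}|f(n)|\ll u\exp(C_1V(u))$ for $u\ge1$.
\end{lem}

\begin{proof}
Let $g$ be the multiplicative function with $g(p)=1$ for $p\notin\cP$ and $g(p^a)=2(a+1)^C$ at all other prime powers. Then $|f|\le g$; in the additive case this follows from $|f(n)|\le\prod_{p^a\| n}(1+|f(p^a)|)$. Since $g(p^a)$ is nondecreasing in $a$, we can write $g(n)=\sum_{d\mid n}g_0(d)$ with $g_0$ multiplicative and nonnegative. Hence
\[
\sum_{n\le u}g(n)\le u\prod_{p\le u}\sum_{a\ge0}\frac{g_0(p^a)}{p^a}.
\]
The factor at $p$ is $1+O(p^{-2})$ if $p\notin\cP$, and at most $1+2^{C+1}/p+O(p^{-2})$ if $p\in\cP$.
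\end{proof}

The next theorem is the only deep arithmetic input. It is due to Erd\H os \cite{Er60}. Ford \cite{Fo08} determined the exact order of magnitude, which is $(\log D)^{-c}(\log\log D)^{-3/2}$ with $c=0.086\ldots$

\begin{thm}\label{table}
For $D\ge3$, the density of the set of integers having a divisor in $(D,2D]$ is $O((\log D)^{-1/12})$.
\end{thm}

The following lemma is a consequence of the variance bound in \cite{HS73}. We include its short proof.

\begin{lem}\label{rough}
Let $w\ge2$ and $M\in\na$. The set of $n$ such that each of $n+1,\dots,n+M$ has a prime factor $\le w$ has density $O((\log w)/M)$.
\end{lem}

\begin{proof}
Let $q=\prod_{p\le w}p$ and $\beta=\varphi(q)/q$. Choose $n$ uniformly modulo $q$, and let $S$ be the number of $j\in[M]$ with $\gcd(n+j,q)=1$. Then $\E S=\beta M$. The indicator function of the reduced residues modulo $q$ has Fourier coefficient of modulus $\beta/\varphi(s)$ at the frequency $a/s$, where $s\mid q$ and $\gcd(a,s)=1$. Therefore
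\[
\operatorname{Var}S\le\beta^2\sum_{s\mid q}\frac1{\varphi(s)^2}\sum_{a=1}^{s-1}\Bigl|\sum_{j=1}^Me(aj/s)\Bigr|^2.
\]
Complete periods can be removed from the innermost sum, so by Parseval's identity the sum over $a$ is at most $sM$. Thus
\[
\operatorname{Var}S\le\beta^2M\prod_{p\le w}\Bigl(1+\frac p{(p-1)^2}\Bigr)\ll\beta^2M\log w.
\]
Now apply Chebyshev's inequality to the event $S=0$.
\end{proof}

We will use Azuma's inequality \cite{Az67} in the following form, obtained by treating real and imaginary parts separately. If $S$ is a sum of at most $M$ complex martingale differences, each of modulus at most $1$, then
\begin{equation}\label{azuma}
\PP(|S|\ge s)\le4\exp\bigl(-s^2/(4M)\bigr)\qquad(s>0).
\end{equation}

Finally, let $\pi_\lambda$ be the Poisson distribution with mean $\lambda$. It is unimodal, its largest value is $O(\lambda^{-1/2})$, and it gives mass at most $\exp(-\lambda/8)$ to $[0,\lambda/2]$. For $\lambda\le1$, its total variation distance from the $\{0,1\}$-valued distribution with mean $\lambda$ is at most $\lambda^2$.

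\begin{lem}\label{flat}
Let $\Pi\in\na$ satisfy $\Pi\max_w\pi_\lambda(w)\le\frac12$. There is a probability distribution $\tilde\pi$ on the integers $w\ge\Pi$ which is constant on each block $[q\Pi,(q+1)\Pi)$, $q\in\na$, and satisfies $\pi_\lambda(w)\le2\tilde\pi(w)$ for all $w\ge\Pi$.
\end{lem}

\begin{proof}
On each block, replace $\pi_\lambda$ by its maximum over that block. By unimodality, the oscillations of $\pi_\lambda$ on the blocks add up to at most $2\max\pi_\lambda$. The new function therefore has total mass at most $1+2\Pi\max\pi_\lambda\le2$. Normalize it.
\end{proof}

\section{Digits of arithmetic and geometric progressions}\label{dig}

Fix $b\ge2$ and an integer $h\ne0$. In the multiplicative case fix also a prime $\ell\mid b$. For $j\geq1$ put
\[
\Pi_j=\varphi(b)\,b^j.
\]

\begin{defn}\label{prog}
A \emph{progression of type $k$} is a function of $w\in\na$ of the form
\begin{itemize}
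\item $\psi(w)=A+kw$, with $A,k\in\z$ and $k\ne0$, in the additive case;
\item $\psi(w)=Ak^w$, with $A,k\in\z$, $|k|\ge2$ and $\ell\nmid Ak$, in the multiplicative case.
\end{itemize}
\end{defn}

The next lemma says that, as the low digits of $w$ are revealed one after another, the low digits of $\psi(w)$ are revealed too, and each new group of them brings cancellation.

\begin{lem}\label{digit}
For every integer $G$ which is sufficiently large in terms of $b,h,k$, the following holds for all progressions $\psi$ of type $k$, all $j\ge1$ and all $w\ge\Pi_j$:
\begin{enumerate}[\rm(i)]
\item $\psi(w+\Pi_j)\equiv\psi(w)\pmod{b^j}$;
\item if $j\ge2G$, then $\displaystyle\sum_{i=0}^{b^G-1}e\bigl(h\psi(w+i\Pi_{j-G})/b^j\bigr)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In the additive case (i) is clear. The sum in (ii) is geometric with ratio $e(hk\varphi(b)/b^G)$. This is a $b^G$th root of unity, and it differs from $1$ once $b^G>|hk|\varphi(b)$.

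In the multiplicative case write $b=b_1b_2$, where $b_1$ is coprime to $k$ and every prime factor of $b_2$ divides $k$. Note that $\ell\mid b_1$. Since $w\ge b^j$, we have $b_2^j\mid\psi(w)$. Since $\varphi(b_1^j)\mid\Pi_j$, we have $k^{\Pi_j}\equiv1\pmod{b_1^j}$. This gives (i).

For (ii), write $k^{\Pi_{j-G}}=1+\kappa$. Then $b_1^{j-G}\mid\kappa$, and hence $b_1^j\mid\kappa^2$. It follows that
\[
\psi(w+i\Pi_{j-G})=\psi(w)(1+\kappa)^i\equiv\psi(w)+i\kappa\psi(w)\pmod{b^j}.
\]
The sum is thus geometric with ratio $\zeta=e(h\kappa\psi(w)/b^j)$, and $\zeta^{b^G}=1$.

It remains to see that $\zeta\ne1$. The integer $k_1=k^{\Pi_1}$ is different from $1$. It is congruent to $1$ modulo $\ell$, and modulo $4$ if $\ell=2$. Therefore $v_\ell(k_1^n-1)=v_\ell(k_1-1)+v_\ell(n)$ for all $n\in\na$. Taking $n=b^{j-G-1}$ and using $\ell\nmid\psi(w)$, we get
\[
v_\ell\bigl(h\kappa\psi(w)\bigr)=v_\ell\bigl(h(k_1-1)\bigr)+(j-G-1)v_\ell(b).
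\]
This is less than $v_\ell(b^j)$ as soon as $G\ge v_\ell(h(k_1-1))$.
\end{proof}

Now let $G$ be as in the lemma, let $I,J$ be integers with $2G\le I\le J$, and let $\cD$ be a set with $R\ge1$ elements. Given $\cR\subset\cD\times[2J]$, we say that a pair $(d,n)\in\cD\times[J]$ is \emph{covered} by $\cR$ if $(d,n+j)\in\cR$ for some $j$ with $2G\le j\le I$.

\begin{prop}\label{ld}
Let $Y_{d,i}$, for $(d,i)\in\cD\times[2J]$, be integer-valued random variables. Suppose that $Y_{d,i}$ is constant when $(d,i)\notin\cR$, and that
\[
Y_{d,i}=\psi_{d,i}(q_{d,i}\Pi_I+U_{d,i})\quad\text{when }(d,i)\in\cR.
\]
Here the $\psi_{d,i}$ are fixed progressions of type $k$, the $q_{d,i}$ are fixed positive integers, and the $U_{d,i}$ are independent and uniform on $\{0,\dots,\Pi_I-1\}$. Put
\[
Z_{d,n}=e\Bigl(h\sum_{j=1}^JY_{d,n+j}\,b^{-j}\Bigr).
\]
Then, for every $\eps>0$,
\[
\PP\Bigl(\Bigl|\sum_{(d,n)\text{ \rm covered}}Z_{d,n}\Bigr|\ge\eps RJ\Bigr)\le4G\exp\Bigl(-\frac{\eps^2RJ}{4G^2}\Bigr).
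\]
\end{prop}

\begin{proof}
Let $\cF_{d,n}$ be the $\sigma$-algebra generated by the residues
\[
U_{d,i}\bmod\Pi_{\min(i-n,\,I)},\qquad(d,i)\in\cR,\ \ i>n.
\]
These $\sigma$-algebras decrease as $n$ increases. The variable $Z_{d,n}$ depends only on the residues $Y_{d,n+j}\bmod b^j$. By Lemma \ref{digit}(i), it is $\cF_{d,n}$-measurable.

We claim that
\begin{equation}\label{md}
\E(Z_{d,n}\mid\cF_{d,n+G})=0\quad\text{if $(d,n)$ is covered.}
\end{equation}
Choose $j\in[2G,I]$ with $(d,n+j)\in\cR$. Condition on the residue of $U_{d,n+j}$ modulo $\Pi_{j-G}$ and on all the other variables $U_{d,i}$. This conditioning is finer than $\cF_{d,n+G}$. Under it, $Z_{d,n}$ is a constant multiple of $e(hY_{d,n+j}/b^j)$, and the residue of $U_{d,n+j}$ modulo $\Pi_j$ is uniformly distributed among its $b^G$ possible values. So \eqref{md} follows from Lemma \ref{digit}.

Fix a residue class modulo $G$, and consider the covered pairs $(d,n)$ with $n$ in this class. List them one value of $d$ after another, and for each $d$ in the order of decreasing $n$. By \eqref{md} and the independence between different values of $d$, the corresponding $Z_{d,n}$ form a sequence of at most $RJ$ martingale differences. Apply \eqref{azuma} with $s=\eps RJ/G$, and sum over the $G$ classes.
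\end{proof}

Note that the exponent in this bound is proportional to the number $RJ$ of digits, although $\cR$ may be much smaller. This will be essential.

\section{Prime factors in a short window}\label{win}

\subsection{Choice of parameters}\label{par}

Assume that $f$ satisfies either the hypotheses of Theorem \ref{mult}, or those of Theorem \ref{add} together with the divergence condition. Thus $V(u)\to\infty$.

Let $\cK$ be the set of values other than $\iota$ which $f$ takes at infinitely many primes. By \eqref{growth}, this set is finite and nonempty. Every $k\in\cK$ is a legitimate type in Definition \ref{prog}: in the multiplicative case we have $k\ne\pm1$ and $\ell\nmid k$, hence $|k|\ge2$.

Fix an integer $h\ne0$, a number $0<\eps<1$, and an integer $G$ for which Lemma \ref{digit} holds for all $k\in\cK$. From now on $N\to\infty$. Implied constants and rates of convergence may depend on $f,b,h,\eps,G$, but on nothing else. Put $V=V(N)$, so that $V\to\infty$ and $V\le\log\log N+O(1)$. Define
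\begin{gather*}
D=\bigl\lfloor\exp\bigl((\log V)^{1/3}\bigr)\bigr\rfloor,\qquad
I=\bigl\lfloor(\log V)^{2/3}\bigr\rfloor,\qquad
J=\lfloor V^2\rfloor,\qquad H=4DJ,\\
z=V^7,\qquad y=N^{1/V^5},\qquad
Q=\prod_{p\le z}p^{\lfloor z\rfloor},\qquad X=Q\lfloor DN/Q\rfloor.
\end{gather*}
Then
\begin{equation}\label{sizes}
D=V^{o(1)},\qquad\Pi_I=V^{o(1)},\qquad Q=N^{o(1)},\qquad X\sim DN.
\end{equation}
We take $N$ so large that the following hold:
\begin{itemize}
\item $2G\le I\le J$ and $2D\le H\le V^3<z<y$;
\item $f(p)\in\cK\cup\{\iota\}$ for all $p>2D$;
\item $d\prod_{p\le z}p^2$ divides $Q$ for every $d\le2D$.
\end{itemize}

Our set of dilation factors is
\[
\cD=\{d\in\na:D<d\le(1+\eps)D\},\qquad R=|\cD|.
\]
For large $N$ we have $R\ge\eps D/2$, and hence
\begin{equation}\label{RJ}
RJ\ge\eps H/8.
\end{equation}

Let $x$ be uniformly distributed on $\{0,1,\dots,X-1\}$, and put
\[
r=x\bmod Q,\qquad n_d=\lfloor x/d\rfloor\quad(d\in\cD).
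\]
The residue $r$ is uniformly distributed. The residue of $n_d$ modulo $Q/d$ is determined by $r$ and is also uniformly distributed.

We study the window $x+1,\dots,x+H$. A prime $p$ is called \emph{small} if $p\le z$, \emph{medium} if $z<p\le y$, and \emph{large} if $p>y$. For $t\in[H]$ and $k\in\cK$ let
\begin{align*}
W_{t,k}&=|\{p\text{ medium}:f(p)=k,\ p\mid x+t\}|,\\
L_{t,k}&=|\{p\text{ large}:f(p)=k,\ p\mid x+t\}|.
\end{align*}

\subsection{Small primes}

For $(d,i)\in\cD\times[2J]$ define $t(d,i)$ by
\begin{equation}\label{pos}
d(n_d+i)=x+t(d,i).
\end{equation}
Then $t(d,i)=di-(r\bmod d)$ depends only on $r$, and it belongs to the set
\[
T_r=\{t\in[H]:r+t\text{ has a divisor in }\cD\}.
\]

Call $(d,i)$ \emph{private} if $n_d+i$ has no prime factor $p\le2D$ and is not divisible by the square of a small prime. The set of private pairs depends only on $r$. We denote it by $\cR_r$. The name is explained by the following observation.

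\begin{lem}\label{priv}
If $(d,i)$ is private and $t(d',i')=t(d,i)$, then $(d',i')=(d,i)$. In particular, $|\cR_r|\le|T_r|$.
\end{lem}

\begin{proof}
By \eqref{pos}, $d'$ divides $d(n_d+i)$. As $d'\le2D$, it is coprime to $n_d+i$, so it divides $d$. Since $d'>D\ge d/2$, we get $d'=d$, and then $i'=i$.
\end{proof}

\begin{defn}
The residue $r$ is \emph{regular} if
\begin{enumerate}[(a)]
\item no $r+t$ with $t\in[H]$ is divisible by $p^{\lfloor z\rfloor}$ for a small prime $p$;
\item $|T_r|\le H(\log V)^{-1/40}$;
\item at most $\eps RJ$ pairs $(d,n)\in\cD\times[J]$ are not covered by $\cR_r$.
\end{enumerate}
\end{defn}

\begin{lem}\label{reg}
The residue $r$ is regular with probability $1-o(1)$.
\end{lem}

\begin{proof}
Condition (a) fails with probability at most $Hz2^{-\lfloor z\rfloor}=o(1)$.

By Theorem \ref{table},
\[
\E|T_r|\ll H(\log D)^{-1/12}\ll H(\log V)^{-1/36}.
\]
So (b) holds with probability $1-o(1)$, by Markov's inequality.

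If $(d,n)$ is not covered, then either each of the integers $n_d+n+j$ with $2G\le j\le I$ has a prime factor $\le2D$, or one of them is divisible by $p^2$ for some $2D<p\le z$. By Lemma \ref{rough}, the probability of this is
\[
\ll\frac{\log(2D)}{I-2G+1}+\frac ID=o(1),
\]
uniformly in $(d,n)$. Markov's inequality now gives (c).
\end{proof}

\subsection{Medium primes}

For $k\in\cK$ put
\[
\lambda_k=\sum_{z<p\le y,\ f(p)=k}\frac1p.
\]
By Mertens' theorem, $\sum_{k\in\cK}\lambda_k=V-O(\log V)$. We can therefore choose $k_0\in\cK$, depending on $N$, such that
\begin{equation}\label{k0}
\lambda_{k_0}\ge\frac V{2|\cK|}.
\end{equation}

Let $W^*=(W^*_{t,k})_{t\in[H],\,k\in\cK}$ be an array of independent random variables, where $W^*_{t,k}$ has distribution $\pi_{\lambda_k}$. The next lemma is a version of the Kubilius model. Since the window grows with $N$, we give a direct proof by Brun's pure sieve.

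\begin{lem}\label{poisson}
The conditional distribution of $W=(W_{t,k})$ given $r$ is at total variation distance $o(1)$ from the distribution of $W^*$, uniformly in $r$.
\end{lem}

\begin{proof}
Condition on $r$, and let $S$ be the set of medium primes in $\cP$. Each $p\in S$ exceeds $H$, so it divides $x+t$ for at most one $t\in[H]$. Let $\xi_p$ be this $t$, and put $\xi_p=0$ if there is none. Let $\xi'_p$, for $p\in S$, be independent variables with values in $\{0,1,\dots,H\}$ and with $\PP(\xi'_p=t)=1/p$ for $t\in[H]$. We first compare $\xi$ with $\xi'$. Put
\[
\Lambda=\sum_{p\in S}\frac Hp\le V^4,\qquad\rho=\lceil10V^4\rceil.
\]

For disjoint sets $A,B\subset S$ and a function $a\colon A\to[H]$, consider the event
\[
\mathcal E(A,a,B)=\{\xi=a\text{ on }A,\ \ \xi_p\ne0\text{ for all }p\in B\}.
\]
It confines $x$ to $H^{|B|}$ residue classes modulo $\prod_{p\in A\cup B}p$, and this modulus is coprime to $Q$. So its conditional probability is
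\[
\prod_{p\in A}\frac1p\prod_{p\in B}\frac Hp+O\bigl(H^{|B|}Q/X\bigr).
\]
For $\xi'$ the same formula holds without the error term.

By the Bonferroni inequalities, the indicator of the event $\{\xi=a$ on $A$, $\xi=0$ off $A\}$ differs from
\[
\sum_{B\subset S\setminus A,\ |B|<\rho}(-1)^{|B|}\mathbf 1_{\mathcal E(A,a,B)}
\]
by at most $\sum_{|B|=\rho}\mathbf 1_{\mathcal E(A,a,B)}$. The same is true for $\xi'$. We take expectations and sum over all $(A,a)$ with $|A|\le\rho$. The set $S$ has at most $y^\rho$ subsets of size at most $\rho$, so we obtain
\[
\sum_{|\operatorname{supp}u|\le\rho}\bigl|\PP(\xi=u\mid r)-\PP(\xi'=u)\bigr|
\le2\exp(\Lambda)\frac{\Lambda^\rho}{\rho!}+O\bigl((yH)^{2\rho}Q/X\bigr).
\]
The first term is $o(1)$, because $\Lambda\le\rho/10$ and $\rho!\ge(\rho/3)^\rho$. The second is $N^{-1+o(1)}$, because $\rho\log(yH)\ll(\log N)/V$. Moreover, $\xi'$ has more than $\rho$ nonzero coordinates with probability at most $\Lambda^\rho/\rho!=o(1)$. Hence $\xi$ and $\xi'$ are at total variation distance $o(1)$.

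The variable $\xi'_p$ describes placing, with probability $H/p$, one point at a uniformly chosen location in $[H]$. Place instead a Poisson number of points, with mean $H/p$, at independent uniform locations. Doing this for all $p\in S$ changes the joint distribution by at most
\[
\sum_{p>z}(H/p)^2\ll H^2/z=o(1)
\]
in total variation. After this change, the numbers of points at the various locations are independent Poisson variables with mean $1/p$. Summing them over the primes with $f(p)=k$ yields $W^*$.
\end{proof}

\subsection{Large primes}

About the large primes we need only a crude upper bound. Let $\cL_r$ be the set of all arrays of nonnegative integers, indexed by $T_r\times\cK$, whose entries add up to at most $H(\log V)^2$.

\begin{lem}\label{large}
\begin{enumerate}[\rm(i)]
\item With probability $1-o(1)$, the restriction of $L=(L_{t,k})$ to $T_r\times\cK$ belongs to $\cL_r$, and no $x+t$ with $t\in[H]$ is divisible by the square of a prime $p>z$.
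\item We have $|\cL_r|\le\exp(o(H))$, uniformly over regular $r$.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\in[H]$ and $q\in\na$ we have $\PP(q\mid x+t)\le2/q$, and this probability vanishes for $q>2X$. Hence
\[
\E\sum_{t,k}L_{t,k}\le2H\sum_{y<p\le2X}\frac1p\ll H\log V.
\]
Likewise, a square $p^2$ with $p>z$ divides some $x+t$ with probability $O(H/z)$. Together with Markov's inequality, this gives (i).

For (ii), put $m=\lceil|\cK|H(\log V)^{-1/40}\rceil$ and $s=\lceil H(\log V)^2\rceil$. If $r$ is regular, then
\[
|\cL_r|\le\binom{s+m}m\le\Bigl(\frac{3(s+m)}m\Bigr)^m=\exp\bigl(O(m\log\log V)\bigr)=\exp(o(H)).\qedhere
\]
\end{proof}

\section{Proofs of the normality theorems}\label{main}

\begin{proof}[Proof of Theorem \ref{mult} and of sufficiency in Theorem \ref{add}]
We keep the notation of Section \ref{win} and verify \eqref{weyl} for $\alpha=\alpha_b(f)$.

\medskip
\emph{Step 1. Averaging over dilations.} Put
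\[
F(n)=e\Bigl(h\sum_{j=1}^Jf(n+j)b^{-j}\Bigr).
\]
We have $V(N+j)\le V+\log(1+j)$. So \eqref{tail} and Lemma \ref{mean} give
\begin{align*}
\frac1N\sum_{0\le n<N}|e(hb^n\alpha)-F(n)|
&\ll\sum_{j>J}\frac{b^{-j}}N\sum_{m\le N+j}|f(m)|\\
&\ll\exp(C_1V)\sum_{j>J}(1+j)^{C_1+1}2^{-j}=o(1),
\end{align*}
since $J=\lfloor V^2\rfloor$.

For $d\in\cD$, the variable $n_d$ is uniform on $\{0,\dots,X/d-1\}$, and
\[
(1-\eps-o(1))N\le X/d\le N.
\]
Hence, uniformly for $n\in[J]$, the expectation of $F(n_d+n)$ differs from $\frac1N\sum_{0\le m<N}F(m)$ by at most $2\eps+o(1)$. Setting
\[
\Phi(x)=\frac1{RJ}\sum_{d\in\cD}\sum_{n=1}^JF(n_d+n),
\]
we conclude that
\begin{equation}\label{red}
\Bigl|\frac1N\sum_{0\le n<N}e(hb^n\alpha)\Bigr|\le\E|\Phi(x)|+2\eps+o(1).
\end{equation}

\medskip
\emph{Step 2. Passing to the window.} Let $r$ be regular. For $(d,i)\in\cD\times[2J]$, let $s(d,i)$ be the largest divisor of $n_d+i$ composed of small primes. By \eqref{pos} and condition (a), it is determined by $r$.

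For an array $\nu=(\nu_{t,k})$ of nonnegative integers indexed by $T_r\times\cK$, define
\[
Y_{d,i}(\nu)=
\begin{cases}
f(s(d,i))+\sum_{k\in\cK}k\,\nu_{t(d,i),k}&\text{in the additive case},\\[4pt]
f(s(d,i))\prod_{k\in\cK}k^{\nu_{t(d,i),k}}&\text{in the multiplicative case},
\end{cases}
\]
and
\[
\Phi_r(\nu)=\frac1{RJ}\sum_{(d,n)\text{ covered by }\cR_r}e\Bigl(h\sum_{j=1}^JY_{d,n+j}(\nu)\,b^{-j}\Bigr).
\]
When $W$, $L$ or $W^*$ appears as an argument of these functions, we mean its restriction to $T_r\times\cK$.

By \eqref{pos}, the integers $n_d+i$ and $x+t(d,i)$ have the same prime factors exceeding $z$. On the event described in Lemma \ref{large}(i), none of these factors is repeated, and therefore
\[
f(n_d+i)=Y_{d,i}(W+L)\quad\text{for all }(d,i)\in\cD\times[2J].
\]
Using condition (c) and Lemma \ref{reg}, we see that with probability $1-o(1)$ the residue $r$ is regular and
\begin{equation}\label{max}
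|\Phi(x)|\le\eps+\max_{L'\in\cL_r}|\Phi_r(W+L')|.
\end{equation}
The right hand side depends only on $r$ and $W$. The actual large prime factors no longer appear in it.

\medskip
\emph{Step 3. The estimate in the Poisson model.} We claim that, uniformly over regular $r$,
\begin{equation}\label{model}
\PP\Bigl(\max_{L'\in\cL_r}|\Phi_r(W^*+L')|\ge\eps\Bigr)=o(1).
\end{equation}
Let $\mathcal A$ be the event that $W^*_{t,k_0}\ge\Pi_I$ for all $t\in[H]$. By \eqref{sizes} and \eqref{k0}, for large $N$ we have $\Pi_I\le\lambda_{k_0}/2$, so
\[
\PP(\mathcal A^c)\le H\exp(-\lambda_{k_0}/8)=o(1).
\]
For the same reason $\Pi_I\max\pi_{\lambda_{k_0}}=o(1)$. Let $\tilde\pi$ be the distribution given by Lemma \ref{flat} with $\lambda=\lambda_{k_0}$ and $\Pi=\Pi_I$.

Fix $L'\in\cL_r$. For $(d,i)\in\cR_r$ put $w_{d,i}=W^*_{t(d,i),k_0}$. By Lemma \ref{priv}, these are distinct entries of $W^*$, and $w_{d,i}$ does not affect $Y_{d',i'}(W^*+L')$ for any $(d',i')\ne(d,i)$. Condition on all the other entries of $W^*$. Then $Y_{d,i}(W^*+L')$ is constant for $(d,i)\notin\cR_r$, while
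\[
Y_{d,i}(W^*+L')=\psi_{d,i}(w_{d,i})\quad\text{for }(d,i)\in\cR_r,
\]
where $\psi_{d,i}$ is a progression of type $k_0$. In the multiplicative case we must check here that the leading coefficient is not divisible by $\ell$. For a private pair, $s(d,i)$ is a product of distinct primes exceeding $2D$. So this coefficient is a product of elements of $\cK\cup\{1\}$, none of which is divisible by $\ell$.

On $\mathcal A$, the joint distribution of the $w_{d,i}$ is bounded pointwise by $2^{|\cR_r|}$ times that of independent variables with distribution $\tilde\pi$. A variable with distribution $\tilde\pi$ has the form $q\Pi_I+U$, where $q\ge1$ and $U$ is uniform on $\{0,\dots,\Pi_I-1\}$ and independent of $q$. After conditioning on the values of $q$ we can apply Proposition \ref{ld}. In view of \eqref{RJ}, we get
\[
\PP\bigl(\mathcal A\cap\{|\Phi_r(W^*+L')|\ge\eps\}\bigr)\le2^{|\cR_r|}\cdot4G\exp\Bigl(-\frac{\eps^3H}{32G^2}\Bigr).
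\]
By Lemma \ref{priv} and condition (b), $|\cR_r|=o(H)$. By Lemma \ref{large}(ii), there are at most $\exp(o(H))$ choices of $L'$. Summing over them, we bound the left hand side of \eqref{model} by
\[
\PP(\mathcal A^c)+\exp\Bigl(o(H)-\frac{\eps^3H}{32G^2}\Bigr)=o(1).
\]

\medskip
\emph{Step 4. Conclusion.} For a fixed regular $r$, the event in \eqref{model} is a single event concerning the array $W^*$. By Lemma \ref{poisson}, it still has probability $o(1)$ when $W^*$ is replaced by $W$, conditioned on $r$.\footnote{The union bound has been taken inside the model, so the error in Lemma \ref{poisson} is incurred only once. It need not be exponentially small.} Together with \eqref{max}, this shows that $|\Phi(x)|\le2\eps$ with probability $1-o(1)$. Since $|\Phi|\le1$, it follows from \eqref{red} that
\[
\limsup_{N\to\infty}\Bigl|\frac1N\sum_{0\le n<N}e(hb^n\alpha)\Bigr|\le4\eps.
\]
As $\eps$ and $h$ were arbitrary, $\alpha$ is normal in base $b$.
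\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{add}]
Suppose that $\sum_{f(p)\ne0}1/p<\infty$. By \eqref{growth}, we can choose $P$ so large that
\[
\delta=\sum_{p^a>P}\frac{|f(p^a)|}{p^a}<\frac1{20}.
\]
Write $f=f_1+f_2$, where $f_1(n)$ is the sum of $f(p^a)$ over the prime powers $p^a\|n$ with $p^a\le P$. The function $f_1$ is periodic, say with period $q$, and $\sum_{n\le u}|f_2(n)|\le\delta u$ for all $u$. With $\alpha=\alpha_b(f)$, formula \eqref{tail} gives
\[
(b^q-1)b^n\alpha\equiv\sum_{j\ge1}\bigl(f_2(n+q+j)-f_2(n+j)\bigr)b^{-j}\pmod1.
\]
The average over $0\le n<N$ of the absolute value of the right hand side is at most $2\delta+o(1)$. So for $h=b^q-1$ the average in \eqref{weyl} stays within $4\pi\delta+o(1)$ of $1$. Since $4\pi\delta<1$, it does not tend to zero.
\end{proof}

\section{Applications to Lambert series}\label{ex}

\subsection{Series over primes}

For a set $\mathcal S$ of primes, let $\omega_{\mathcal S}(n)$ be the number of $p\in\mathcal S$ dividing $n$. This function is additive, and
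\[
\alpha_b(\omega_{\mathcal S})=\sum_{p\in\mathcal S}\frac1{b^p-1}.
\]
Applying Theorem \ref{add} to $\omega_{\mathcal S}$, and to the number of prime factors counted with multiplicity, we obtain the following.

\begin{cor}\label{primes}
Let $b\ge2$. The number $\sum_{p\in\mathcal S}1/(b^p-1)$ is normal in base $b$ if and only if $\sum_{p\in\mathcal S}1/p=\infty$. In particular, $\sum_p1/(b^p-1)$ is normal in base $b$. So is $\sum_p\sum_{a\ge1}1/(b^{p^a}-1)$.
\end{cor}

\begin{rem}
Erd\H os conjectured that $\sum_{n\in A}1/(2^n-1)$ is irrational for every infinite set $A\subset\na$ (see \cite[p.~62]{EG80}). He proved this in \cite{Er68} when the elements of $A$ are pairwise coprime and $\sum_{n\in A}1/n<\infty$. His theorem and Corollary \ref{primes} together settle the conjecture for every infinite set of primes.
\end{rem}

\begin{cor}
Let $\mathcal S_1,\dots,\mathcal S_m$ be pairwise disjoint sets of primes, each with a divergent sum of reciprocals, and let $\alpha_i=\sum_{p\in\mathcal S_i}1/(b^p-1)$. Then the sequence $(b^n\alpha_1,\dots,b^n\alpha_m)$ is equidistributed modulo $1$ in $\mathbb R^m$. In particular, $1,\alpha_1,\dots,\alpha_m$ are linearly independent over $\mathbb Q$.
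\end{cor}

\begin{proof}
For integers $h_1,\dots,h_m$, not all zero, Theorem \ref{add} applies to $f=\sum_ih_i\omega_{\mathcal S_i}$. Hence $\sum_ih_i\alpha_i$ is normal in base $b$, and both claims follow, the first by Weyl's criterion.
\end{proof}

In the terminology of \cite{BDM20}, the positions of the digit $1$ in the binary expansion of $\sum_p1/(2^p-1)$ form a classical normal set. By the results of that paper, this set contains arbitrarily long geometric progressions, as well as solutions of every equation $ix+jy=kz$ with coefficients $i,j,k\in\na$.

\subsection{Series over all integers}

\begin{cor}\label{divisors}
If $b$ is not a power of $2$, then each of the numbers
\[
\sum_{n=1}^\infty\frac1{b^n-1},\qquad\sum_{n=1}^\infty\frac1{b^n+1},\qquad\sum_{n\text{ \rm squarefree}}\frac1{b^n-1}
\]
is normal in base $b$. If $b$ is not a power of $3$, then $\sum_n\tau(n)/(b^n-1)$ is normal in base $b$.
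\end{cor}

\begin{proof}
The first three numbers equal $\alpha_b(f)$ for
\[
f(n)=\tau(n),\qquad f(n)=\sum_{d\mid n}(-1)^{d-1},\qquad f(n)=2^{\omega(n)},
\]
respectively. These functions are multiplicative, satisfy \eqref{growth}, and take the value $2$ at every odd prime. Apply Theorem \ref{mult} with an odd prime $\ell\mid b$.

The last number corresponds to $f(n)=\sum_{d\mid n}\tau(d)$, for which $f(p^a)=\binom{a+2}2$ and $f(p)=3$. Here we take a prime $\ell\mid b$ other than $3$.
\end{proof}

The restriction on the base is not merely a feature of the proof.

\begin{prop}
If $b=2^k$ with $k\ge3$, then $\sum_n1/(b^n-1)$ is not normal in base $b$.
\end{prop}

\begin{proof}
Let $\mathsf s(m)$ be the sum of the binary digits of $m$. This function is subadditive and submultiplicative, and $\mathsf s(a+1)\le\lfloor a/2\rfloor+1$. So if $n=2^am$ with $m$ odd, then $\mathsf s(\tau(n))$ is at most $\mathsf s(a+1)$ times the number of square divisors of $m$. The total number of square divisors of the odd integers up to $u$ is at most $\frac{\pi^2}{16}u+\sqrt u$. Furthermore,
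\[
\sum_{a\ge0}\frac{\mathsf s(a+1)}{2^a}=4\sum_{i\ge0}\frac1{2^{2^i}+1}<2.4.
\]
It follows that
\[
\sum_{n\le N}\mathsf s(\tau(n))\le2.4\cdot\frac{\pi^2}{16}N+O(\sqrt N).
\]
The integer $\lfloor b^N\alpha_b(\tau)\rfloor$ is the sum of $\sum_{n\le N}\tau(n)b^{N-n}$ and a nonnegative integer of size $O(N)$. Hence its binary digit sum is at most $1.49N$ for large $N$. If $\alpha_b(\tau)$ were normal in base $b$, this digit sum would be asymptotic to $kN/2\ge1.5N$.
\end{proof}

Thus the normality of $\sum_n1/(b^n-1)$ in base $b$ is decided for every $b$ except $2$ and $4$. We have not been able to settle these two cases.

\begin{ques}
Does the Erd\H os--Borwein constant $\sum_n1/(2^n-1)$ fail to be normal in base $2$?
\end{ques}

We expect that it does, on purely heuristic grounds. Typically $\tau(n)$ equals $2^v$ times a bounded odd number, so the term $\tau(n)2^{-n}$ occupies a bounded number of binary places near $n-v$. If these places were distributed locally like a Poisson process, then the limit in \eqref{weyl} for $h=1$ would be a convergent infinite product of nonzero factors. Our method does not decide this, because in base $2$ a private pair no longer randomizes a long string of digits.

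\end{document}
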